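\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rd}{\operatorname{rd}}

\title{Zeros of Forms over Wildly Ramified $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every form of degree $d$ in more than $d^2$ variables over a $p$-adic field has a non-trivial zero, once the root discriminant of the field exceeds a bound depending on $d$ alone. No condition is placed on $p$ or on the residue field.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$. Artin's conjecture predicts that forms of degrees $d_1,\dots,d_r$ over $K$ in more than $d_1^2+\dots+d_r^2$ variables have a common non-trivial zero. Examples built from norm forms show that fewer variables never suffice, and Lang \cite{Lang} proved the corresponding statement for $\F_q((T))$. The conjecture fails for quartic forms over $\Q_2$ (Terjanian \cite{Terjanian}), and over each $K$ it fails in some degree (Alemu \cite{Alemu}). One therefore fixes the degrees and asks over which fields it holds.

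By the theorem of Ax and Kochen \cite{AK} it holds when $p$ is large. For a fixed prime much less is available; see \cite{HBsurvey} for a survey. Minimisation and Hensel's Lemma settle certain special cases when the residue field is large, among them forms of degree $5$, $7$ or $11$ \cite{BL,LL} and systems of quadratic forms \cite{HBquad}. The case of a fixed prime and high ramification was recently taken up by Kartas \cite{Kartas}. Building on \cite{JK}, he showed that for every $d$ there is a finite totally ramified extension of $\Q_p$ such that all untilts of $\F_p((t^{1/p^\infty}))$ containing it satisfy the conjecture in degree $d$. Those fields are perfectoid, and so of infinite degree over $\Q_p$. None of these results provides a finite extension of $\Q_2$ over which the conjecture holds for, say, quartic forms.

We shall prove an Ax--Kochen theorem for finite extensions in which ramification takes the place of a large prime. Normalise the valuation by $v(p)=1$. If $\mathfrak{D}$ is the different of $K/\Q_p$, then the root discriminant of $K$ is $\rd(K)=p^{v(\mathfrak{D})}$.

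\begin{theorem}\label{main}
For all positive integers $d_1,\dots,d_r$ there is a number $R=R(d_1,\dots,d_r)$ with the following property. Let $p$ be any prime and $K$ a finite extension of $\Q_p$ with $\rd(K)\geq R$. Then any forms $F_1,\dots,F_r$ over $K$ of degrees $d_1,\dots,d_r$ in $n>d_1^2+\dots+d_r^2$ variables have a common non-trivial zero in $K^n$.
\end{theorem}

The fields $\Q_p(\zeta_{p^m})$ and $\Q_p(p^{1/p^m})$ have residue field $\F_p$ and root discriminant at least $p^{m-1}$, and the root discriminant does not decrease in extensions. Thus the theorem applies to these fields, and to all their finite extensions, when $m$ is large in terms of the degrees. It also has a global consequence.

\begin{corollary}\label{global}
For every $d\geq 2$ there is an integer $N$ such that Artin's conjecture in degree $d$ holds over every $p$-adic field containing a primitive $N$-th root of unity, for all $p$. Over every number field containing such a root of unity, each non-singular form of degree $d$ in more than $(d-1)2^d$ variables has a non-trivial zero.
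\end{corollary}

Theorem \ref{main} is deduced from an explicit version of Chevalley's theorem \cite{Chevalley} modulo powers of $p$. For a vector $\mathbf{x}$ we put $v(\mathbf{x})=\min_i v(x_i)$.

\begin{theorem}\label{cong}
Let $d_i,k_i$ be positive integers with $\rd(K)\geq d_ip^{k_i}$ for $1\leq i\leq r$. Let $F_i\in\OO_K[x_1,\dots,x_n]$ be polynomials of degree at most $d_i$ without constant term. Then there is an $\mathbf{x}\in\OO_K^n$ with
\[
F_i(\mathbf{x})\equiv 0 \pmod{p^{k_i}}\quad (1\leq i\leq r)
\qquad\text{and}\qquad
v(\mathbf{x})\leq\frac1n\sum_{i=1}^r d_ik_i .
\]
\end{theorem}

What matters here is that the bound is linear in the $k_i$, as it is in equal characteristic. In the extensions of Chevalley's theorem to prime power moduli given in \cite{Schanuel,CFS}, the number of variables required grows exponentially with the exponent of the modulus. Some hypothesis on $K$ is necessary: Terjanian's example contains a quartic form in $9$ variables over $\Z_2$ with no primitive zero modulo $4$, although $dk/n=8/9$.

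To prove Theorem \ref{cong} we regard $\OO_K/p^k$ as the set of $p^k$-torsion points of a Lubin--Tate group. When the different is large, a uniformiser of $K$ is a root of high multiplicity of its own minimal polynomial modulo $p^k$. Using the prismatic Dieudonn\'e theory of Ansch\"utz and Le Bras \cite{ALB}, we deduce that a polynomial of degree $d$ defines a morphism of schemes into the $p^k$-torsion of a $p$-divisible group of dimension $d$. Chevalley's interpolation argument can then be carried out in the Lubin--Tate coordinate. The approximate zeros so obtained may be too singular for Hensel's Lemma, and we pass to exact zeros by a model-theoretic argument.

\section{Preliminaries}
Let $C$ be the completion of an algebraic closure of $K$. We write $A=W(\OO_C^\flat)$ for Fontaine's ring, $\varphi$ for its Frobenius automorphism and $\theta\colon A\to\OO_C$ for the usual surjection. Let $W$ be the ring of integers of the maximal unramified subfield of $K$. We embed $W$ in $A$ in such a way that $\theta$ is $W$-linear. Fix a uniformiser $\pi$ of $K$ and let $E\in W[T]$ be its minimal polynomial, an Eisenstein polynomial of degree $e$. Let $u\in A$ be the Teichm\"uller lift of a compatible system of $p$-power roots of $\pi$. Then
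\[
\xi:=E(u)
\]
generates the kernel of $\theta$.

We use the quasisyntomic topology of Bhatt, Morrow and Scholze \cite[Section 4]{BMS}. By a \emph{test ring} we mean a $p$-torsion-free quasiregular semiperfectoid $\OO_C$-algebra; the ring $\OO_C$ is one. Sheaves are understood to be sheaves on the category of test rings. We shall use that the $p$-completion of a filtered colimit of faithfully flat syntomic algebras over a test ring is a quasisyntomic cover of it.

\begin{lemma}[{\cite[Section 4.4]{BMS}}]\label{basis}
Every $p$-torsion-free quasisyntomic $\OO_C$-algebra has a quasisyntomic cover by a test ring, and all terms of the completed \v{C}ech nerve of such a cover are test rings.
\end{lemma}

A finite locally free group scheme is syntomic over its base. Applying Lemma \ref{basis} to its coordinate ring, we obtain the following by faithfully flat descent.

\begin{corollary}\label{yoneda}
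Let $G$ and $G'$ be finite locally free group schemes over $\OO_C$. Any family of maps of sets $G(S)\to G'(S)$ which is natural in the test ring $S$ is induced by a morphism of $\OO_C$-schemes $G\to G'$.
\end{corollary}

Each quasiregular semiperfectoid $\OO_C$-algebra $S$ has an initial prism $(\Delta_S,(\xi))$. Here $\Delta_S$ is a $(p,\xi)$-adically complete $A$-algebra in which $\xi$ is not a zero divisor, and it carries a Frobenius endomorphism $\varphi$ compatible with that of $A$. It depends functorially on $S$. We have $\Delta_{\OO_C}=A$, and $\Delta_\kappa=W(\kappa)$ for a perfect field $\kappa$ of characteristic $p$.

\begin{lemma}[{\cite[Sections 7 and 12]{BS}}]\label{prism}
The structure map $S\to\Delta_S/\xi$ is $p$-completely faithfully flat, and the image of the composite $\Delta_S\xrightarrow{\varphi}\Delta_S\to\Delta_S/\xi$ is $S$. The functor $S\mapsto\Delta_S$ satisfies quasisyntomic descent in the derived sense.
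\end{lemma}

For a test ring $S$ it follows that $\Delta_S/\xi$ and $\Delta_S$ are $p$-torsion-free and that
\begin{equation}\label{saturated}
S\cap p^k(\Delta_S/\xi)=p^kS .
\end{equation}
It also follows that $S\mapsto\Delta_S/p^k$ is a sheaf.

A \emph{Dieudonn\'e module} over $S$ is a finite projective $\Delta_S$-module $M$ with a $\varphi$-linear map $\varphi_M\colon M\to M$ whose linearisation has cokernel killed by $\xi$. Morphisms are linear maps commuting with Frobenius. Let $I_M$ be the image of $\varphi_M(M)$ in $M/\xi M$, which is an $S$-module. One calls $M$ \emph{admissible} if $I_M$ is finite projective over $S$ and the map $(\Delta_S/\xi)\otimes_SI_M\to M/\xi M$ is injective.

\begin{lemma}[{\cite[main theorem and Section 1.4]{ALB}}]\label{dieudonne}
For quasiregular semiperfectoid $S$ there is an anti-equivalence, compatible with base change, between $p$-divisible groups over $S$ and admissible Dieudonn\'e modules over $S$. It takes $\Q_p/\Z_p$ to $(\Delta_S,\varphi)$. The group attached to $M$ has height $\operatorname{rank}M$ and dimension $\operatorname{rank}M-\operatorname{rank}I_M$.
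\end{lemma}

From model theory we need the following principle, a proof of which is given in \cite{vdD}.

\begin{lemma}[Ax--Kochen--Ershov]\label{ake}
Two henselian valued fields of residue characteristic zero are elementarily equivalent if their residue fields are elementarily equivalent and their value groups are elementarily equivalent.
\end{lemma}

In particular, an ultraproduct of $p$-adic fields with $p\to\infty$ is elementarily equivalent to the ultraproduct of the fields $\F_q((T))$ with the same residue fields. Together with Lang's theorem this gives the result of \cite{AK} in the following form.

\begin{corollary}\label{largep}
Given $d_1,\dots,d_r$, there is a $p_0$ such that Artin's conjecture for these degrees holds over all finite extensions of $\Q_p$ with $p>p_0$.
\end{corollary}

\section{Proof of Theorem \ref{cong}}
We say that an $h\times h$ matrix $X$ over $A$ has \emph{type $j$} if $X=UJV$, where $U,V\in GL_h(A)$ and $J$ is the diagonal matrix whose first $j$ entries are $\xi$ and whose other entries are $1$. Our first step is to describe the points of the $p$-divisible group attached to such a matrix. Much more general descriptions, in the language of $F$-gauges, are due to Gardner and Madapusi \cite{GM}. We derive the concrete statement we need from Lemma \ref{dieudonne}.

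\begin{lemma}\label{points}
Let $X$ have type $j$. There is a $p$-divisible group $H$ over $\OO_C$ of height $h$ and dimension $j$ such that, naturally in the test ring $S$,
\begin{align}
T_pH(S)&=\{x\in\Delta_S^h:\varphi(x)=Xx\},\label{tate}\\
H[p^k](S)&=\{x\in(\Delta_S/p^k)^h:\varphi(x)=Xx\}\label{torsion}
\end{align}
for all $k\geq1$. The projection $T_pH\to H[p^k]$ is reduction modulo $p^k$.
\end{lemma}

\begin{proof}
Let $M$ be the free $A$-module on $m_1,\dots,m_h$, with $\varphi_M(m_i)=\sum_lX_{il}m_l$. Then $I_M$ is the row space of $\theta(X)$, a free direct summand of $\OO_C^h$ of rank $h-j$. So $M$ is admissible, and we let $H$ be the corresponding group. By Lemma \ref{dieudonne} the elements of $T_pH(S)=\operatorname{Hom}(\Q_p/\Z_p,H_S)$ are the morphisms $M\otimes_A\Delta_S\to\Delta_S$. Recording the images of the $m_i$ gives \eqref{tate}.

Let $\mathcal{F}$ be the sheaf on the right of \eqref{torsion}. Both $T_pH\to H[p^k]$ and $T_pH\to\mathcal{F}$ have kernel $p^kT_pH$, the latter because $\Delta_S$ is $p$-torsion-free. The first map is a surjection of sheaves, since multiplication by $p$ on $H$ is finite, syntomic and surjective. It remains to show that the second map is a surjection of sheaves.

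Take an element of $\mathcal{F}(S)$, lift it to $x\in\Delta_S^h$ and write $x=\varphi^{-1}(U)y$. Then
\[
\varphi(y)\equiv JVx\pmod{p^k}.
\]
For $i\leq j$ the class of $\varphi(y_i)$ modulo $\xi$ therefore lies in $p^kS$, by Lemma \ref{prism} and \eqref{saturated}. Every element of $S$ is the class of some $\varphi(y')$. After changing $y_i$ by a multiple of $p^k$ we may thus assume that $\xi$ divides $\varphi(y_i)$ for all $i\leq j$. Now write $\varphi(y)-JVx=p^kc$. As $\Delta_S/\xi$ is $p$-torsion-free, the first $j$ entries of $c$ are divisible by $\xi$. Hence $c=JVb$ for some $b\in\Delta_S^h$, and
\[
\varphi(x)-Xx=p^kXb .
\]
It suffices to solve
\begin{equation}\label{inhom}
\varphi(w)=X(w+b)
\end{equation}
over a cover of $S$, for then $x-p^kw$ is a section of $T_pH$ lifting our element.

Let $M'$ be the free $\Delta_S$-module on $m_0,m_1,\dots,m_h$, with
\[
\varphi_{M'}(m_0)=m_0,\qquad \varphi_{M'}(m_i)=\sum_{l=1}^hX_{il}(m_l+b_lm_0)\quad(1\leq i\leq h).
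\]
The elements $m_0$ and $m_l+b_lm_0$ form a basis, so $M'$ is admissible for the same reason as $M$. Let $H'$ be its $p$-divisible group over $S$. The morphism $\Delta_S\to M'$ given by $1\mapsto m_0$ corresponds to a homomorphism $\rho\colon H'\to\Q_p/\Z_p$. A splitting of $\rho$ over a test ring $S'$ is a morphism $M'\otimes\Delta_{S'}\to\Delta_{S'}$ with $m_0\mapsto1$, and the images of $m_1,\dots,m_h$ then solve \eqref{inhom}.

To split $\rho$, let $Y_l\subseteq H'[p^l]$ be the fibre over $p^{-l}\in\Q_p/\Z_p$. It is open and closed in $H'[p^l]$, hence finite locally free and syntomic over $S$. We claim that it is faithfully flat. This can be checked at a closed point of $\operatorname{Spec}S$, whose residue field $\kappa$ is perfect of characteristic $p$. If $\rho_\kappa$ killed $H'_\kappa[p]$, it would be divisible by $p$. By Lemma \ref{dieudonne} the basis vector $m_0$ would then be divisible by $p$ in $M'\otimes W(\kappa)$, which is absurd. So some geometric point of $H'_\kappa[p]$ maps to $p^{-1}$. Dividing it by $p^{l-1}$ gives a point of $H'_\kappa[p^l]$ whose image has order $p^l$, and the claim follows.

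Multiplication by $p$ makes the $Y_l$ an inverse system. The completed colimit of their coordinate rings is a quasisyntomic cover of $S$ over which $\rho$ splits, and by Lemma \ref{basis} it can be refined to a cover by a test ring.
\end{proof}

We apply this with $h=[K:\Q_p]$. Put
\[
\Lambda_S=\OO_K\otimes_{\Z_p}\Delta_S,\qquad \Lambda=\OO_K\otimes_{\Z_p}A,
\]
and let $\varphi$ act on these rings through the second factor. A fixed $\Z_p$-basis of $\OO_K$ identifies $\Lambda_S$ with $\Delta_S^h$, compatibly with $\varphi$. Since $W$ is finite \'etale over $\Z_p$, there is a decomposition $\Lambda=\Lambda_0\times\Lambda_1$ into finite free $A$-algebras with
\[
\Lambda_0=\OO_K\otimes_WA=A[T]/(E(T)).
\]
Set $\gamma=T-u\in\Lambda_0$ and $g=(\gamma,1)\in\Lambda$, and let $X_j$ be the matrix of multiplication by $g^j$ on $\Lambda=A^h$. The next lemma is the only place where the ramification of $K$ is used.

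\begin{lemma}\label{type}
The matrix $X_1$ has type $1$. If $j,k\geq1$ and $\rd(K)\geq jp^k$, then $X_j$ is congruent modulo $p^k$ to a matrix of type $j$.
\end{lemma}

\begin{proof}
Write $E=\sum_la_lT^l$ and $E_i=\sum_l\binom{l}{i}a_lT^{l-i}$. Expanding $E(u+\gamma)=0$ gives
\begin{equation}\label{taylor}
\xi+E_1(u)\gamma+E_2(u)\gamma^2+\dots+\gamma^e=0
\end{equation}
in $\Lambda_0$. We first show that $p^k$ divides $E_i$ for $1\leq i<j$. The different is generated by $E'(\pi)=\sum_{l=1}^e la_l\pi^{l-1}$, and the valuations of the non-zero terms of this sum are distinct modulo $\Z$. Hence
\[
v(la_l)>v(\mathfrak{D})-1\geq k+v(i)-1\qquad(1\leq l\leq e).
\]
As $v$ takes integer values on $W\setminus\{0\}$, we get $v(la_l)\geq k+v(i)$. The assertion now follows from the identity $i\binom{l}{i}a_l=\binom{l-1}{i-1}la_l$. Since $E_e=1$, we also see that $j\leq e$.

Let $Q=\sum_{i\geq j}E_i(u)\gamma^{i-j}$, which is monic of degree $e-j$ in $\gamma$. By \eqref{taylor} we have $\gamma^jQ\equiv-\xi$ modulo $p^k$. The elements
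\[
-Q,\ -\gamma Q,\ \dots,\ -\gamma^{j-1}Q,\quad 1,\ \gamma,\ \dots,\ \gamma^{e-j-1}
\]
form an $A$-basis of $\Lambda_0$. Modulo $p^k$, multiplication by $\gamma^j$ sends them to
\[
\xi,\ \xi\gamma,\ \dots,\ \xi\gamma^{j-1},\quad \gamma^j,\ \gamma^{j+1},\ \dots,\ \gamma^{e-1}.
\]
The $A$-linear map which has exactly these values, and which is the identity on $\Lambda_1$, has type $j$. For $j=1$ the relation $\gamma Q=-\xi$ is exact and requires no hypothesis.
\end{proof}

Let $G$ be the $p$-divisible group attached to $X_1$. It has dimension $1$, and
\[
G[p^k](S)=\{y\in\Lambda_S/p^k:\varphi(y)=gy\}.
\]
The elements of $\OO_K$ act on $\Lambda$ by matrices over $\Z_p$ which commute with $X_1$. Thus $\OO_K$ acts on $G$, inducing multiplication on the sets above. The Tate module $T_pG(\OO_C)\subseteq\Lambda$ is free of rank $h$ over $\Z_p$, and so it is free of rank one over $\OO_K$. We fix a generator $t$. It satisfies $\varphi(t)=gt$, and we identify $\OO_K/p^k$ with $G[p^k](\OO_C)$ by $x\mapsto xt$.

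\begin{lemma}\label{morphism}
Let $F\in\OO_K[x_1,\dots,x_n]$ have degree at most $d$, where $d\geq1$. Suppose that $1\leq l\leq k$ and $\rd(K)\geq dp^l$. Then there are a $p$-divisible group $H$ of dimension $d$ over $\OO_C$ and a morphism of $\OO_C$-schemes
\[
f\colon G[p^k]^n\longrightarrow H[p^l]
\]
such that, for $\mathbf{x}\in(\OO_K/p^k)^n$, we have $f(\mathbf{x})=0$ if and only if $F(\mathbf{x})\equiv0\pmod{p^l}$.
\end{lemma}

\begin{proof}
By Lemmas \ref{type} and \ref{points} there is an $H$ of dimension $d$ with
\[
H[p^l](S)=\{y\in\Lambda_S/p^l:\varphi(y)=g^dy\}.
\]
Let $F^*(x_0,\dots,x_n)$ be the form of degree $d$ with $F^*(1,\mathbf{x})=F(\mathbf{x})$. The map $\varphi$ is an endomorphism of the $\OO_K$-algebra $\Lambda_S/p^k$. Hence for $y_1,\dots,y_n\in G[p^k](S)$ we have
\[
\varphi\bigl(F^*(t,y_1,\dots,y_n)\bigr)=F^*(gt,gy_1,\dots,gy_n)=g^dF^*(t,y_1,\dots,y_n).
\]
Reducing $F^*(t,y_1,\dots,y_n)$ modulo $p^l$ thus defines a natural map $G[p^k](S)^n\to H[p^l](S)$. By Corollary \ref{yoneda} it comes from a morphism $f$, and on $\OO_C$-points
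\[
f(\mathbf{x})=F(\mathbf{x})t^d\in\Lambda/p^l .
\]

The ring $\Lambda$ is $\pi$-torsion-free. If $t$ were divisible by $\pi$ in $\Lambda$, then $t/\pi$ would lie in $T_pG(\OO_C)$ by \eqref{tate}, contrary to the choice of $t$. The ring $\Lambda/\pi=(\OO_K/\pi)\otimes_{\F_p}\OO_C^\flat$ is reduced, so $t^d$ is not divisible by $\pi$ either. It follows that $F(\mathbf{x})t^d$ is divisible by $p^l$ precisely when $F(\mathbf{x})$ is.
\end{proof}

It remains to compare functions supported at the origin on the source and on the target of $f$. We recall that the identity component of a $p$-divisible group of dimension $d$ over $\OO_C$ is a formal Lie group in $d$ variables \cite[Chapter II]{Messing}. The Tate module of the identity component of $G$ is a non-zero saturated $\OO_K$-submodule of $\OO_Kt$, so $G$ is connected. Choose a coordinate $z$ on $G$, and write $[a](z)\in z\OO_C[[z]]$ for the action of $a\in\OO_K$. The map $a\mapsto[a]'(0)$ is a ring homomorphism $\OO_K\to\OO_C$ and $\pi^e/p$ is a unit, whence
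\begin{equation}\label{tangent}
v\bigl([\pi^b]'(0)\bigr)=b/e\qquad(b\geq0).
\end{equation}
In what follows a function is an element of the coordinate ring over $\OO_C$, and a point is an $\OO_C$-point.

\begin{lemma}\label{delta}
\emph{(i)} If $H$ is a $p$-divisible group of dimension $d$ over $\OO_C$, then there is a function on $H[p^l]$ which equals $p^{dl}$ at the origin and vanishes at all other points.

\emph{(ii)} If a function $\Psi$ on $G[p^k]^n$ vanishes at all points other than the origin, then $v(\Psi(0))\geq nk$.
\end{lemma}

\begin{proof}
(i) Let $w=(w_1,\dots,w_d)$ be coordinates on the identity component of $H$. We can write $[p^l](w)=\Theta(w)w$, where $\Theta$ is a $d\times d$ matrix over $\OO_C[[w]]$ and $\Theta(0)$ is $p^l$ times the identity. At a non-zero point killed by $p^l$ we have $\Theta(w)w=0$, and so $\det\Theta(w)=0$. Take $\det\Theta$ on the identity component of $H[p^l]$ and $0$ on the other components.

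(ii) By Weierstrass preparation $[p^k](z)$ is a unit times $zP(z)$, where $P$ is a monic polynomial with $v(P(0))=k$. The roots of $zP(z)$ are the points of $G[p^k]$, and they are simple because $C$ has characteristic zero. The function $\Psi$ is represented by a polynomial in $\OO_C[z_1,\dots,z_n]$ of degree at most $\deg P$ in each variable. Such a polynomial is determined by its values at the points. Hence $\Psi=cP(z_1)\cdots P(z_n)$ for some $c\in C$. Comparing leading coefficients shows that $c\in\OO_C$, and the assertion follows.
\end{proof}

We can now prove Theorem \ref{cong}. Put $\sigma=\sum_id_ik_i$, and let $a$ be the least integer exceeding $e\sigma/n$. If the theorem fails, then every solution of the congruences lies in $\pi^a\OO_K^n$. Choose an integer $k\geq\max_ik_i$ such that $b:=ek-a$ is non-negative.

Apply Lemma \ref{morphism} to each $F_i$ with $l=k_i$, pull back the functions given by Lemma \ref{delta}(i), and multiply them. We obtain a function $\Phi$ on $G[p^k]^n$ which equals $p^\sigma$ at the solutions of the congruences and vanishes at all other points. The origin is a solution, so $\Phi(0)=p^\sigma$. Consider
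\[
\Psi=\Phi\cdot\prod_{i=1}^n\frac{[\pi^b](z_i)}{z_i}.
\]
Every solution is killed by $\pi^b$. At a non-zero solution some $z_i$ is non-zero while $[\pi^b](z_i)=0$. Therefore $\Psi$ vanishes at all points other than the origin. By Lemma \ref{delta}(ii) and \eqref{tangent} we find
\[
nk\leq v(\Psi(0))=\sigma+\frac{nb}{e}=\sigma+nk-\frac{na}{e}.
\]
Thus $a\leq e\sigma/n$, contrary to the choice of $a$. This proves Theorem \ref{cong}.

\section{Proof of Theorem \ref{main}}
Setting variables equal to zero, we may assume that $n=d_1^2+\dots+d_r^2+1$. By a \emph{system} we shall mean forms of degrees $d_1,\dots,d_r$ in $n$ variables. A field has property $\mathcal{P}$ if every system over it has a non-trivial zero. A valued field of residue characteristic $p$ has property $\mathcal{P}_k$ if every system over its valuation ring has a zero modulo $p^k$ which is primitive, that is, has a unit coordinate. These are first-order properties.

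For an individual system there is no fixed modulus which decides solubility. The next lemma shows that a fixed modulus does suffice when all systems are considered at once. Its proof uses the standard decomposition of a valuation of mixed characteristic (see \cite{PR}), together with Basarab's idea \cite{Basarab} of comparing valued fields through their residue rings.

\begin{lemma}\label{transfer}
For every prime $p$ there is an integer $k\geq1$, depending only on $p$ and the degrees, such that every finite extension of $\Q_p$ with property $\mathcal{P}_k$ has property $\mathcal{P}$.
\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be the class of $\aleph_1$-saturated henselian valued fields of characteristic $0$ and residue characteristic $p$ whose value group $\Gamma$ is a $\Z$-group. The last condition means that $\Gamma$ has a least positive element $1$ and that $\Gamma/\Z$ is divisible. If the lemma is false, then by compactness some $L\in\mathcal{C}$ has all the properties $\mathcal{P}_k$ but does not have $\mathcal{P}$.

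The following construction applies to every member of $\mathcal{C}$. The ring $\OO_L[1/p]$ is a henselian valuation ring with maximal ideal $\mathfrak{p}=\bigcap_kp^k\OO_L$. Its residue field $L^\circ$ has characteristic zero. Its value group is $\Gamma/\Gamma_0$, where $\Gamma_0$ is the smallest convex subgroup containing the value of $p$. This quotient is divisible because $\Z\subseteq\Gamma_0$, and it is non-trivial by saturation. The ring $\OO_L/\mathfrak{p}$ is a henselian valuation ring of $L^\circ$ whose value group $\Gamma_0$ is again a $\Z$-group. By saturation we also have
\begin{equation}\label{limit}
\OO_L/\mathfrak{p}=\varprojlim_k\OO_L/p^k .
\end{equation}

The field $L^\circ$ has property $\mathcal{P}$. Indeed, a system over $L^\circ$ can be scaled to have coefficients in $\OO_L/\mathfrak{p}$, and can then be lifted to $\OO_L$. The lift has a primitive zero modulo each $p^k$, and by saturation it has one modulo $\mathfrak{p}$. We shall reach a contradiction by showing that $L$ and $L^\circ$ are elementarily equivalent as fields.

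Let $L_1$ be an $\aleph_1$-saturated elementary extension of the valued field $(L^\circ,\OO_L/\mathfrak{p})$. Then $L_1\in\mathcal{C}$. Regard the towers $(\OO_L/p^k)_k$ and $(\OO_{L_1}/p^k)_k$, with their reduction maps, as many-sorted structures. The first is also the tower of $L^\circ$, so the two are elementarily equivalent. Both are $\aleph_1$-saturated, being interpreted in $L$ and $L_1$.

Call two finite tuples from the respective inverse limits matched if the countable families of their components have the same type. The empty tuples are matched, and matched tuples satisfy the same polynomial equations over $\Z$. An $\aleph_1$-saturated structure realises all types in countably many variables over countable sets. Hence, whenever an element is added to one of two matched tuples, an element can be added to the other so that they remain matched. This back-and-forth system shows that the two inverse limits are elementarily equivalent rings. By \eqref{limit}, their fields of fractions $L^\circ$ and $L_1^\circ$ are elementarily equivalent.

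All non-trivial divisible ordered abelian groups are elementarily equivalent. We may therefore apply Lemma \ref{ake} to the valuation rings $\OO_L[1/p]$ and $\OO_{L_1}[1/p]$. It shows that the field $L$ is elementarily equivalent to $L_1$, and hence to $L^\circ$.
\end{proof}

By Corollary \ref{largep} we need only consider the finitely many primes $p\leq p_0$. Fix one of them, let $k$ be as in Lemma \ref{transfer}, and put $d=\max_id_i$. Suppose that
\begin{equation}\label{threshold}
\rd(K)\geq dp^{dnk},
\end{equation}
and let $F_1,\dots,F_r$ be a system over $\OO_K$. Theorem \ref{cong} with $k_i=d_ink$ provides a vector $\mathbf{x}$ such that
\[
v(F_i(\mathbf{x}))\geq d_ink\quad(1\leq i\leq r),\qquad v(\mathbf{x})\leq k\sum_{i=1}^rd_i^2=k(n-1).
\]
Dividing $\mathbf{x}$ by a power of $\pi$, we obtain a primitive vector $\mathbf{y}$ with
\[
v(F_i(\mathbf{y}))\geq d_ink-d_ik(n-1)\geq k\qquad(1\leq i\leq r).
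\]
Thus $K$ has property $\mathcal{P}_k$, and so it has property $\mathcal{P}$. Taking for $R$ the largest of the bounds \eqref{threshold} for $p\leq p_0$, we obtain Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{global}]
Let $R$ and $p_0$ belong to a single form of degree $d$. Choose $m$ with $2^{m-1}\geq R$ and put $N=4\prod_{p\leq p_0}p^m$. A $p$-adic field containing $\zeta_N$ is covered by Theorem \ref{main} if $p\leq p_0$, and by Corollary \ref{largep} otherwise. A number field containing $\zeta_N$ has no real place. As $(d-1)2^d\geq d^2$, a form in more than $(d-1)2^d$ variables has a non-trivial zero in each of its completions. Non-singular forms in this many variables satisfy the Hasse principle, by Skinner's extension of Birch's theorem to number fields \cite{Skinner}; see also \cite{FM}.
\end{proof}

The proof of Lemma \ref{transfer} gives no explicit value for $R$. For an individual non-singular form $F$ over $\OO_K$ of degree $d\geq2$ the lemma can be avoided. Let $\lambda$ be the valuation of the resultant of the partial derivatives of $F$, so that $v(\nabla F(\mathbf{y}))\leq\lambda$ for all primitive $\mathbf{y}$. If $\rd(K)\geq dp^k$, then Theorem \ref{cong} gives a primitive $\mathbf{y}$ with $v(F(\mathbf{y}))\geq k(1-d^2/n)$, and Hensel's Lemma produces a zero when this exceeds $2\lambda$.

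One may ask whether the root discriminant in Theorem \ref{main} can be replaced by the degree $[K:\Q_p]$. Our argument does not show this. The tamely ramified extensions of $\Q_p$ have $\rd(K)<p$, and Lemma \ref{type} does not apply to them.

\end{document}
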